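\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\mathsf d}
\DeclareMathOperator{\Var}{Var}

\title{The mean field limit of the Euclidean matching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading constant of the random bipartite matching problem on the $d$-dimensional torus, up to an error which is exponentially small in $d$. For every norm, and for every power $p$ up to a multiple of $d$, it is given by the M\'ezard--Parisi solution of the assignment problem with independent costs. In particular the normalized constant tends to $\pi^2/6$ when $p=d$, and the constant of the quadratic Euclidean problem is $(d+\log(\pi d)+2-4\gamma)/(2\pi e)+o(1)$. The main step is to show that the marginal cost of a point nearly solves the cavity equation.
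\end{abstract}

\tableofcontents

\section{Introduction}

Random matching problems come in two families, which have been studied with different tools. In the Euclidean problem two samples of $n$ points are drawn in a $d$-dimensional domain, and the cost of a pair is a power of its distance. In the mean field problem, also known as random assignment, the $n^2$ costs are independent. The second problem has been solved exactly. The purpose of this paper is to show that in high dimension its solution also solves the first one, with an exponentially small error.

Let $D$ be the torus $\T^d=\R^d/\Z^d$ or the cube $[0,1]^d$. We endow $D$ with the distance $\dist$ induced by a norm on $\R^d$, whose unit ball has volume $\omega_d$. Given independent uniform points $X_i$, $Y_i$ in $D$, set $\mu^n=\frac1n\sum_{i\le n}\delta_{X_i}$ and $\nu^n=\frac1n\sum_{i\le n}\delta_{Y_i}$, so that
\[
W_p^p(\mu^n,\nu^n)=\min_{\pi}\frac1n\sum_{i=1}^n\dist(X_i,Y_{\pi(i)})^p,
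\]
where $\pi$ runs over permutations. For $d\ge3$ and $p\ge1$ the quantity of interest is
\begin{equation}\label{eq:c}
c_{p,d}=\lim_{n\to\infty}n^{p/d}\,\E\left[W_p^p(\mu^n,\nu^n)\right].
\end{equation}
To our knowledge, the rigorous results on the leading term for $d\ge2$ can be summarized as follows (the first two items refer to the Euclidean norm).
\begin{itemize}
\item For $d=2$ there is an additional factor $(\log n)^{p/2}$ \cite{AKT84}. The constant was computed by Ambrosio, Stra and Trevisan \cite{AST19} for $p=2$, following the ansatz of \cite{CLPS14}, and recently in \cite{AGGT26} for all finite $p$ on the torus.
\item For $d\ge3$ the limit \eqref{eq:c} exists on the cube, see \cite{DY95,BM02} for $p=1$, \cite{BB13} for $p<d/2$ and \cite{GT21} for all $p$. The role of the boundary conditions is studied in \cite{HW26}. These results do not provide the value of the limit, and \cite[Section~6]{AST19} points out that the ansatz does not even suggest a value for $c_{2,d}$.
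\item For $d\to\infty$, Talagrand \cite{T92} proved that $\omega_d^{1/d}c_{1,d}=1+O(d^{-1}\log d)$ for every norm.
\end{itemize}

On the mean field side, let $w_{ij}$ be independent and uniform in $[0,n]$. For every $\alpha>0$ the limit in probability
\begin{equation}\label{eq:beta}
\beta(\alpha)=\lim_{n\to\infty}\min_\pi\frac1n\sum_{i=1}^nw_{i\pi(i)}^\alpha
\end{equation}
exists and is a finite constant. This is due to Aldous \cite{A92} for $\alpha=1$, W\"astlund \cite{W12} for $\alpha<1$ and Larsson \cite{La21} for $\alpha>1$. For $r=1/\alpha\ge1$ the formula of M\'ezard and Parisi \cite{MP85}, proved in \cite{A01,W12,Sa15}, reads
\begin{equation}\label{eq:MP}
\beta(\alpha)=-r\int_\R f\log f\dd t,\qquad f(t)=\exp\left(-\int_{-t}^\infty r(t+u)^{r-1}f(u)\dd u\right),
\end{equation}
where $f:\R\to[0,1]$. The second identity is the \emph{cavity equation}. In particular $\beta(1)=\pi^2/6$.

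Near the origin, each variable $n\omega_d\dist(X_i,Y_j)^d$ on the torus has the same law as $w_{ij}$. M\'ezard and Parisi \cite{MP88} therefore proposed the mean field constant as an approximation of the Euclidean one, and treated the correlations along cycles as a perturbation, see also \cite{LPS17}. A cycle of given length has an exponentially small weight in $d$, but the sum over all lengths is not under control. In fact, the simulations of \cite{HBM98} for $p=1$ suggested a relative error of order $d^{-2}$, which was interpreted as an effect invisible at every order of the expansion. We prove that the approximation is correct, and that in the bipartite problem there is no such effect.

\begin{theorem}[Main result]\label{thm:main}
For every $\bar\alpha\ge1$ there is $d_0$ with the following property. If $d\ge d_0$, $1\le p\le\bar\alpha d$ and $D=\T^d$ is endowed with any norm, then the limit \eqref{eq:c} exists and
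\[
\left|\,\omega_d^{p/d}\,c_{p,d}-\beta(p/d)\,\right|\le e^{-d/120}.
\]
If in addition $p<d/2$, the limit exists also for $D=[0,1]^d$ and has the same value.
\end{theorem}

\begin{corollary}[Explicit constants]\label{cor:main}
As $d\to\infty$, uniformly in the norm, one has $\omega_dc_{d,d}\to\pi^2/6$ on the torus. For fixed $p\ge1$, on the torus and on the cube,
\[
\omega_d^{p/d}c_{p,d}=1+(1-2\gamma)\frac pd+o\left(\frac1d\right),
\]
where $\gamma$ is Euler's constant. In particular, for the Euclidean norm,
\[
c_{2,d}=\frac{d+\log(\pi d)+2-4\gamma}{2\pi e}+o(1).
\]
\end{corollary}

We have not tried to optimize the number $120$. Besides \cite{T92}, the closest result we know is Penrose's theorem \cite{P96} on the minimal spanning tree in high dimension, which uses the convergence of neighbourhoods to a branching process. For matching this route meets two obstacles. First, neighbourhoods are trees only up to depth $O(d)$, and from this fact alone one cannot expect an error better than a power of $1/d$. Second, local arguments produce partial matchings. Completing them requires transport over arbitrarily large distances, while for $p=d$ doubling the length of an edge already multiplies its cost by $2^d$.

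We now outline the proof. As in \cite{W12}, a point is allowed to remain unmatched at a price $\theta$, and we study the \emph{cavity field} $\psi(y)$, the change in the optimal cost when a point is added at $y$. We give a small fraction $\kappa$ of the points a random price. Adding a point changes the status of at most one other point, and we deduce that its total influence on $\psi$ is of order $\theta/\kappa$ in $L^2$, in any geometry. The sharp Young inequality shows that this influence is spread out, so that averages of $\psi$ over a ball have exponentially small variance. This is enough to obtain the cavity equation up to an exponentially small error.

Next we turn Euclidean points into mean field points, gradually. By the cavity equation the two kinds of points have almost the same marginal cost, so the optimal cost hardly changes. No uniqueness or stability property of the equation is needed. Finally, we let $\theta\to\infty$. Here the same influence bound excludes large regions in which $\psi$ is very negative, and leads to a recursive inequality for its tail.

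The random prices play the role of the small perturbations which enforce decorrelation in disordered systems, see for instance \cite{Mo08}. The use of an interpolation is inspired by \cite{GT02,FT04}.

Section~\ref{sec:prel} contains deterministic facts on matchings, the tools from Poisson calculus and the interpolating models. In Section~\ref{sec:cavity} we prove the three estimates on $\psi$: the influence bound, the cavity equation and the tail bound. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Corollary~\ref{cor:main} in Section~\ref{sec:exp}. Section~\ref{sec:open} lists some questions that we leave open.

\section{Notation and preliminary results}\label{sec:prel}

Throughout, $\alpha=p/d\in[1/d,\bar\alpha]$. We assume that $d$ is large in terms of $\bar\alpha$ only, and that $n$ is large in terms of $d$, $p$ and the norm.

\subsection{Partial matchings}

Let $S$ be a set of locations, $c:S\times S\to[0,\infty)$ a symmetric cost and $\theta>0$. A \emph{point} $z$ has a location, a colour (red or blue) and a \emph{price} $h_z\in[-\theta,\theta]$. A \emph{configuration} $\xi$ is a finite family of points, and $\xi\pm z$ denotes the addition or removal of a point. A matching is a set of disjoint red-blue pairs. We set
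\[
V(\xi)=\min_M\Big\{\sum_{\{u,v\}\in M}c(u,v)+\sum_{z\text{ unmatched}}h_z\Big\},\qquad D_zV(\xi)=V(\xi+z)-V(\xi).
\]
The cavity field at a coloured location $y$ is
\begin{equation}\label{eq:psi}
\psi(y;\xi)=\min\Big\{\theta,\ \min_v\big[c(y,v)-D_vV(\xi-v)\big]\Big\},
\end{equation}
where $v$ runs over the points of $\xi$ of the other colour. Distinguishing the possible partners of $z$ we get $D_zV\le h_z\le\theta$, and then
\begin{equation}\label{eq:DV}
D_zV(\xi)=\min\{h_z,\psi(z;\xi)\},\qquad|\psi|\le\theta,\qquad|D_zV|\le\theta.
\end{equation}
Thus the points $v$ with $c(y,v)\ge2\theta$ can be omitted in \eqref{eq:psi}. Moreover, for any optimal matching of $\xi$ and any $z\in\xi$,
\begin{equation}\label{eq:status}
D_zV(\xi-z)=\begin{cases}h_z&\text{if $z$ is unmatched,}\\ c(z,v)-D_vV(\xi-z-v)&\text{if $z$ is matched to $v$.}\end{cases}
\end{equation}
In the second case $h_z\ge D_zV(\xi-z)\ge\psi(z;\xi-z)$. Hence $z$ is unmatched in every optimal matching if $h_z<\psi(z;\xi-z)$.

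The next lemma is classical: (iii) is due to Shapley \cite{Sh62}, and (iv) is a form of the results of \cite{Le83}. We include the short proof.

\begin{lemma}[Exchange properties]\label{lem:ex}
The following hold, also with the colours interchanged.
\begin{enumerate}
\item[(i)] If $M$ is optimal for $\xi$ and $\xi'=\xi\pm z$, then $\xi'$ has an optimal matching $M'$ such that $M\triangle M'$ is empty or a path starting at $z$.
\item[(ii)] If $\xi'\subset\xi$ and $\xi\setminus\xi'$ contains $r$ red points, then $D_vV(\xi')\le D_vV(\xi-v)$ for all blue $v\in\xi\setminus\xi'$, with at most $r$ exceptions.
\item[(iii)] $D_vV(\xi)$ does not decrease if a point with the colour of $v$ is added to $\xi$, and does not increase if a point of the other colour is added. The same is true of $\psi$.
\item[(iv)] If an optimal matching of $\xi$ joins a red point $u$ to $v$, then every blue $v'\in\xi$ satisfies $D_{v'}V(\xi-v')\le D_vV(\xi-v)+c(u,v')$.
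\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$, $M'$ be optimal for two configurations $\xi$, $\xi'$. The components of $M\triangle M'$ are alternating paths and cycles. We can exchange $M$ and $M'$ on one component, provided that each endpoint belonging to only one configuration is moved to the other one. This preserves the sum of the two costs. In (i), an exchange on a component which avoids $z$ leaves the configurations unchanged, hence preserves optimality. Performing all these exchanges proves (i).

In general, let $z\in\xi\setminus\xi'$, and let $z'$ be the other end of the path starting at $z$, with $z'=z$ if $z$ is unmatched. If $z'=z$ or $z'\in\xi\cap\xi'$, the exchange gives
\begin{equation}\label{eq:exa}
V(\xi)+V(\xi')\ge V(\xi-z)+V(\xi'+z).
\end{equation}
Otherwise, by parity, either $z'\in\xi\setminus\xi'$ and its colour differs from that of $z$, or $z'\in\xi'\setminus\xi$ and the colours agree. In the last case
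\begin{equation}\label{eq:exb}
V(\xi)+V(\xi')\ge V(\xi-z+z')+V(\xi'+z-z').
\end{equation}
In (ii) at most $r$ paths end at a red point of $\xi\setminus\xi'$, and for the others \eqref{eq:exa} holds. The first half of (iii) is the case $r=0$. The second half is \eqref{eq:exa} for $\xi+v$ and $\xi+u$, with $u$, $v$ of different colours. The statement on $\psi$ is the case $h_v=\theta$.

For (iv) let $v'\ne v$, and consider $\xi-u-v$ and $\xi-v'$, with $z=v'$. By \eqref{eq:exa} or \eqref{eq:exb},
\[
V(\xi-u-v)+V(\xi-v')\ge\min\big\{V(\xi-u-v-v')+V(\xi),\ V(\xi-u-v')+V(\xi-v)\big\}.
\]
Since $u$ can be matched to $v'$, the right hand side is at least $V(\xi)+V(\xi-v)-c(u,v')$. We conclude because $V(\xi-u-v)=V(\xi)-c(u,v)\le V(\xi)$.
\end{proof}

\subsection{Poisson processes and convolutions}

Let $\xi$ be a Poisson process with finite intensity $\Lambda$. We use three standard facts \cite[Chapters 4, 18, 19]{LP18}. The Mecke formula states that, for $\Phi\ge0$,
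\[
\E\sum_{z_1,\dots,z_j\in\xi\text{ distinct}}\Phi(z_1,\dots,z_j;\xi-z_1-\dots-z_j)=\int\E\,\Phi(z_1,\dots,z_j;\xi)\dd\Lambda^{\otimes j}.
\]
If $\Phi(\xi)$ grows at most linearly in the number of points, one has the Poincar\'e inequality and, for intensities $\Lambda_s=(1-s)\Lambda_0+s\Lambda_1$, the derivative formula:
\begin{equation}\label{eq:poisson}
\Var\Phi\le\int\E(D_z\Phi)^2\dd\Lambda(z),\qquad\frac{\mathrm d}{\mathrm ds}\E_s\Phi=\int\E_s D_z\Phi\dd(\Lambda_1-\Lambda_0)(z).
\end{equation}

The dimension enters through the sharp Young inequality \cite{Be75,BL76}. For $\ell\ge2$ functions on $\R^d$ and $\ell'=\ell/(\ell-1)$ it gives
\[
\|f_1*\dots*f_\ell\|_\infty\le\Big(\frac{(\ell')^{\ell-1}}{\ell}\Big)^{d/2}\prod_{i=1}^\ell\|f_i\|_{\ell'}.
\]
In particular, for every set $B$ of volume $k$,
\begin{equation}\label{eq:young}
\|\chi_B^{*3}\|_\infty\le(3/4)^{d/2}k^2,\qquad\|\chi_B^{*\ell}\|_\infty\le(e/\ell)^{d/2}k^{\ell-1}.
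\end{equation}

\subsection{The interpolating models}

In order to treat the two problems together, we encode the independent weights in the locations. Let $N=2^n$. A location $x\in S$ consists of a position $\bar x\in\T^d$, a label $i_x\in\{1,\dots,N\}$, a table $\sigma_x\in(\R/n\Z)^N$ and a type $\tau_x\in\{0,1\}$. Identifying $\R/n\Z$ with $[0,n)$, we define
\[
w(x,y)=\begin{cases}n\omega_d\dist(\bar x,\bar y)^d&\text{if }\tau_x=\tau_y=0,\\ \sigma_x(i_y)+\sigma_y(i_x)\bmod n&\text{otherwise,}\end{cases}\qquad c=w^\alpha.
\]
For $s\in[0,1]$, let $\lambda_s/n$ be the law under which the four components are independent, the first three are uniform, and the type is $1$ with probability $s$. The case $s=0$ is the Euclidean problem. The case $s=1$ is the mean field problem, because the weights are independent and uniform given that the labels are distinct. In these two cases we discard the type which does not occur.

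Given $\kappa\in(0,1)$, let $\rho$ be the law of a price which equals $\theta$ with probability $1-\kappa$, and is otherwise uniform in $[-\theta,\theta]$. Points with price less than $\theta$ are called \emph{probes}. From now on $\xi$ is a Poisson process whose intensity $\Lambda$ equals $\lambda\otimes\rho$ on each colour, where $\lambda=\lambda_s$. Thus $\Lambda$ has mass $2n$. We write $\Lambda^b$ for its blue part and $\psi(y)$ for $\psi(y;\xi)$.

Let $A_k(x,y)$ be the indicator of $\{w(x,y)<k\}$. Kernels act on functions, and are composed, by integration with respect to $\lambda$. Let $r_0\in(0,1]$ be the volume of a ball which projects injectively on $\T^d$.

\begin{lemma}[Properties of the models]\label{lem:models}
Let $1\le k\le3^{-d}r_0n$.
\begin{enumerate}
\item[(HO)] Homogeneity: the law of $\psi(y)$ depends only on the type of $y$.
\item[(VG)] Volume growth: for every $x$, the measures of the sets $\{y:\tau_y=0,\ w(x,y)<t\}$ and $\{y:\tau_y=1,\ w(x,y)<t\}$ are $(1-s)t$ and $st$, for all $t\le k$.
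\item[(TS)] Three steps: $A_k^3\le(3/4)^{d/2}k^2+2k^3/n$. If $s=1$ the first term can be omitted.
\item[(MS)] Many steps: if $s=0$ and $\ell^dk\le r_0n$, then $A_k^\ell\le(e/\ell)^{d/2}k^{\ell-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intensity and the red-blue costs are invariant under translations, permutations of the labels (acting also on the tables) and the exchange of colours. They are also invariant if, for some matrix $(a_{ij})$, we add $a_{ij}$ to entry $j$ of the blue points with label $i$ and subtract it from entry $i$ of the red points with label $j$. These maps act transitively on the coloured locations of each type, which proves (HO). Property (VG) is immediate, and (MS) is \eqref{eq:young}.

For (TS), write $A_k^3(x,y)=\iint A_k(x,u)A_k(u,v)A_k(v,y)\dd\lambda(u)\dd\lambda(v)$. The part where the four types are $0$ is bounded by \eqref{eq:young}. The part where $i_v=i_x$ is at most $n^2/N\le1/n$. In the remaining part, the weights defined by tables are independent and uniform once positions, types and labels are fixed. Integrating over the tables replaces at least one of the three kernels by the constant $k/n$, and the other two have integral at most $k$ in each variable. This part is thus at most $k^3/n$.
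\end{proof}

We denote by $F_n^s(\theta)$, or $F_n(\theta)$, the value of $\frac1n\E V$ when all prices are replaced by $\theta$. It is nondecreasing in $\theta$. Since there are $2\kappa n$ probes on average,
\begin{equation}\label{eq:probes}
0\le F_n(\theta)-\tfrac1n\E V(\xi)\le4\theta\kappa.
\end{equation}
For $s\in\{0,1\}$ set $q=\P(\psi(y)=\theta)$. By \eqref{eq:status}, an unmatched point $z$ is a probe or satisfies $\psi(z;\xi-z)=\theta$. By the Mecke formula there are at most $2n(\kappa+q)$ such points on average. Using an optimal matching of $\xi$ as a competitor, we get
\begin{equation}\label{eq:raise}
F_n(\theta')\le F_n(\theta)+4\theta'(\kappa+q)\qquad\text{for all }\theta'\ge\theta.
\end{equation}

\section{Cavity fields}\label{sec:cavity}

\subsection{Influence and variance bounds}

For a point $z$ and a blue location $y$, let
\[
\Delta_z(y)=|\psi(y;\xi+z)-\psi(y;\xi)|.
\]
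The following estimate does not use any property of the cost. Norms are taken with respect to $\lambda$.

\begin{lemma}[Total influence]\label{lem:infl}
For every $z$ one has $\E\|\Delta_z\|_1^2\le(3\theta/\kappa)^2$. The same holds for red locations.
\end{lemma}

\begin{proof}
Set $(\xi^-,\xi^+)=(\xi,\xi+z)$ if $z$ is blue, and $(\xi^-,\xi^+)=(\xi+z,\xi)$ if $z$ is red. By Lemma~\ref{lem:ex}(iii), the set
\[
Z(\xi)=\{v\text{ blue}:\ \psi(v;\xi^-)<h_v<\psi(v;\xi^+)\}
\]
satisfies $\Lambda(Z(\xi))=\frac\kappa{2\theta}\|\Delta_z\|_1$. By the Mecke formula, $\E\Lambda(Z(\xi))^2$ is twice the expected number of unordered pairs $\{v,v'\}\subset\xi$ with $v,v'\in Z(\xi-v-v')$. It suffices to show that there is never more than one such pair.

Fix an optimal matching $M$ of $\xi^+$, and let $U$ be the set of blue points of $\xi$ that it leaves unmatched. For $T\subset U$, let $\Phi(T)$ be the least cost of a matching of $\xi^-$ which leaves $T$ unmatched. The matching $M$ is optimal also for $\xi^+\setminus T$. By Lemma~\ref{lem:ex}(i), some optimal matching of $\xi^-\setminus T$ covers at most one point of $U$. Therefore
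\begin{equation}\label{eq:unit}
\Phi(T)=\min\Big\{\Phi(U),\ \min_{u\in U\setminus T}\Phi(U-u)\Big\}.
\end{equation}
Let $\{v,v'\}$ be a pair as above. Then $h_v<\psi(v;\xi^+-v-v')\le\psi(v;\xi^+-v)$, so that $v\in U$, and likewise $v'\in U$. The inequality $\psi(v;\xi^--v-v')<h_v$ means that $\Phi(\{v'\})<\Phi(\{v,v'\})$. By \eqref{eq:unit}, this forces $\Phi(U-v)<\Phi(U-u)$ for all $u\in U\setminus\{v,v'\}$. The same holds for $v'$. Hence the function $u\mapsto\Phi(U-u)$ is strictly smaller at $v$ and $v'$ than at all other points of $U$, and this determines the pair.
\end{proof}

For a symmetric kernel $Q\ge0$ we set
\[
\mathcal E_Q(x)=\int\E\big[(Q\Delta_z)(x)^2\big]\dd\Lambda(z).
\]
By the Poincar\'e inequality, $\mathcal E_Q(x)$ bounds the variance of any functional $\Phi$ such that $|D_z\Phi|\le(Q\Delta_z)(x)$.

\begin{lemma}[Variance bounds]\label{lem:var}
One has
\begin{equation}\label{eq:var1}
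\frac1n\int\mathcal E_Q\dd\lambda\le18\,\theta^2\kappa^{-2}\sup_{x,y}Q^2(x,y).
\end{equation}
If $2\theta=K^\alpha$ with $1\le K\le3^{-d}r_0n$, and $A=A_K$ satisfies $A^3\le\eta$, then
\begin{equation}\label{eq:var2}
\frac1n\int\mathcal E_A\dd\lambda\le21\,K\theta^2\kappa^{-3/2}\eta^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\|Q\Delta_z\|_2^2=\int\Delta_z\,Q^2\Delta_z\dd\lambda$ and $\Lambda$ has mass $2n$,
\begin{equation}\label{eq:var0}
\frac1n\int\mathcal E_Q\dd\lambda\le2\sup_z\E\big[\|\Delta_z\|_1\|Q^2\Delta_z\|_\infty\big].
\end{equation}
Then \eqref{eq:var1} follows from Lemma~\ref{lem:infl}. For \eqref{eq:var2} we gain one more step from the recursion \eqref{eq:psi}, which gives
\[
\Delta_z(y)\le2\theta A(y,z)+\sum_{u\in\xi\text{ red}}A(y,u)\,d_u,\qquad d_u=|\psi(u;\xi-u+z)-\psi(u;\xi-u)|.
\]
Hence $A^2\Delta_z\le\eta J$, where $J=2\theta+\sum_ud_u$. By the Mecke formula and Lemma~\ref{lem:infl}, $\E J\le6\theta/\kappa$. We also have $A^2\Delta_z\le2\theta K^2$ by (VG). Multiplying the two bounds,
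\[
\E\|A^2\Delta_z\|_\infty^2\le12\,\theta^2K^2\eta/\kappa.
\]
We conclude by the Cauchy--Schwarz inequality in \eqref{eq:var0}, since $6\sqrt{12}<21$.
\end{proof}

\subsection{The cavity equation}

Let $\phi(t)=\min\{1,t^+\}$. For a red location $x$ and $t\le\theta$ define
\[
\Gamma_{x,t}(\xi)=\int\phi\left(\frac{t+D_vV(\xi)-c(x,v)}{\theta\kappa}\right)\dd\Lambda^b(v).
\]
Its expectation is a smoothed version of the integral in the cavity equation. The proof below is a variant of the Chen--Stein method for Poisson approximation.

\begin{proposition}[Approximate cavity equation]\label{prop:cavity}
Under the assumptions of \eqref{eq:var2}, the number $G(t)=\exp(-\E\Gamma_{x,t})$ does not depend on $x$, and
\begin{equation}\label{eq:cavity}
\P(\psi(x)\ge t)-\delta(x)\le G(t)\le\P(\psi(x)>t-\theta\kappa)+\delta(x)\qquad\text{for all }t\le\theta,
\end{equation}
where $\left(\frac1n\int\delta^2\dd\lambda\right)^{1/2}\le10\,K\kappa^{-7/4}\eta^{1/4}$.
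\end{proposition}

\begin{proof}
Fix $x$ and $t$, and let $f(v;\xi)$ be the integrand in $\Gamma=\Gamma_{x,t}$. Since $t+D_vV\le2\theta$, we have $0\le f(v;\xi)\le A(x,v)$. The first assertion then follows from (HO) and (VG). Moreover, by \eqref{eq:DV},
\begin{equation}\label{eq:Df}
\int|f(v;\xi+z)-f(v;\xi)|\dd\Lambda^b(v)\le\frac{(A\Delta_z)(x)}{\theta\kappa}.
\end{equation}
For $r\in[0,1]$ let
\[
\Pi_r=\prod_{v\in\xi\text{ blue}}\big(1-rf(v;\xi-v)\big).
\]
By \eqref{eq:psi}, $\Pi_1=1$ if $\psi(x)\ge t$, and $\Pi_1=0$ if $\psi(x)\le t-\theta\kappa$. The Mecke formula gives
\[
-\frac{\mathrm d}{\mathrm dr}\E\Pi_r=\int\E\Big[f(v;\xi)\prod_{v'\in\xi\text{ blue}}\big(1-rf(v';\xi-v'+v)\big)\Big]\dd\Lambda^b(v).
\]
The product differs from $\Pi_r$ by at most $\sum_{v'}|f(v';\xi-v'+v)-f(v';\xi-v')|$. By the Mecke formula and \eqref{eq:Df}, replacing it with $\Pi_r$ causes an error at most
\[
\frac1{\theta\kappa}\int A(x,v)\,\E(A\Delta_v)(x)\dd\Lambda^b(v)\le\frac{\sqrt{K\mathcal E_A(x)}}{\theta\kappa}.
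\]
After this replacement we obtain $\E[\Gamma\Pi_r]$. By \eqref{eq:Df} again, this differs from $\E\Gamma\,\E\Pi_r$ by at most $\sqrt{\Var\Gamma}\le\sqrt{\mathcal E_A(x)}/(\theta\kappa)$. Thus
\[
\Big|\frac{\mathrm d}{\mathrm dr}\E\Pi_r+\E\Gamma\,\E\Pi_r\Big|\le\delta(x):=\frac{2\sqrt{K\mathcal E_A(x)}}{\theta\kappa}.
\]
Since $\Pi_0=1$ and $\E\Gamma\ge0$, integration yields $|\E\Pi_1-G(t)|\le\delta(x)$, hence \eqref{eq:cavity}. The bound on $\delta$ follows from \eqref{eq:var2}.
\end{proof}

\subsection{Tail bounds}

Proposition~\ref{prop:cavity} gives no information when $\theta\to\infty$ with $d$ fixed. In this regime we average over many steps, and use \eqref{eq:var1}. We set
\[
L=10\bar\alpha+4,\qquad C_0=\beta(\bar\alpha)+3.
\]

\begin{proposition}[Few unmatched points]\label{prop:tail}
Let $s\in\{0,1\}$ and let $m$ be an integer with $d\le m\le n^{1/(2d)}$. If $F_n(m^L)\le C_0$, then
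\[
F_n(\theta')\le F_n(m^L)+\theta'm^{-d/9}\qquad\text{for all }\theta'\ge m^L.
\]
\end{proposition}

\begin{proof}
We choose
\[
\theta=m^L,\quad\kappa=m^{-d/8},\quad k_0=(4C_0+4)^{1/\alpha},\quad j=\lceil k_0m^2\rceil,\quad k=j^5,\quad b=k^\alpha.
\]
By \eqref{eq:raise} it suffices to prove that $q\le50m\kappa$. Notice that $k_0\le(4C_0+4)^d$ and $b\le C(\bar\alpha)m^{10\bar\alpha}$. Since $m\ge d$ and $d$ is large, it follows that
\begin{equation}\label{eq:param}
\begin{gathered}
2\theta\kappa\le1,\qquad96k_0m\kappa\le1,\qquad e^{-m^2/8}\le\kappa^2,\\
36\,\theta^2\kappa^{-2}\Big(\frac e{2m}\Big)^{d/2}\le\kappa,\qquad(m^3+2)(b+1)\le\theta.
\end{gathered}
\end{equation}
Since $n$ is large, we also have $(2m)^dk\le r_0n$. Thus $P=A_k/k$ is a symmetric Markov kernel, and $P^{2m}\le(e/2m)^{d/2}$. This is (MS) if $s=0$, and follows from $\sup P^{2m}\le\sup P^3\le2/n$ if $s=1$.

For a red point $u$, let $H(u,t)$ be the event that $D_vV(\xi+u-v)<-t$ for all blue $v\in\xi$ with $w(u,v)<k$. We shall compare the two nonincreasing functions
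\[
g(t)=\frac1n\int\P(D_vV(\xi)<-t)\dd\Lambda^b(v),\qquad a(t)=\frac1n\int_{\{u\text{ red}\}}\P(H(u,t))\dd\Lambda(u),\qquad t\ge0.
\]
By the Mecke formula, $ng(t)$ is the expected number of blue $v\in\xi$ with $D_vV(\xi-v)<-t$.

\emph{Step 1: the initial bound.} Fix an optimal matching of $\xi$. The expected total cost of its edges is at most $n(F_n(\theta)+2\theta\kappa)\le n(C_0+1)$. Hence on average at most $n/4$ edges have $w\ge k_0$. By \eqref{eq:status}, a blue point $v$ with $D_vV(\xi-v)<0$ is a probe, or lies on such an edge, or is matched to a point $u$ with $w(u,v)<k_0$ and $D_uV(\xi-u-v)>0$. By the Mecke formula and the symmetry between the colours, $g(0)\le\kappa+\frac14+k_0(1-g(0))$. Therefore
\begin{equation}\label{eq:start}
1-g(t)\ge\frac1{4k_0}\qquad\text{for all }t\ge0.
\end{equation}

\emph{Step 2: from blue points to their partners.} A blue point with $D_vV(\xi-v)<-t-b$ is a probe or has a partner $u$. In the second case, by Lemma~\ref{lem:ex}(iv), the configuration $\xi-u$ satisfies $H(u,t)$. Since distinct points have distinct partners,
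\begin{equation}\label{eq:ga}
g(t+b)\le\kappa+a(t).
\end{equation}
Similarly, if $\psi(u;\xi)=\theta$, then \eqref{eq:psi} and Lemma~\ref{lem:ex}(iii) give $D_vV(\xi+u-v)\le c(u,v)-\theta$ for all blue $v\in\xi$. Hence
\begin{equation}\label{eq:qa}
q\le a(\theta-b-1).
\end{equation}

\emph{Step 3: from red points to their neighbours.} Fix a red point $u$, and let $R$ be the number of blue $v\in\xi$ with $w(u,v)<k$, a Poisson variable with mean $k$. Let
\[
\zeta(u)=\frac1k\Lambda^b\{v:\ w(u,v)<k,\ D_vV(\xi)<-t-1\}.
\]
Suppose that $v_1,\dots,v_j$ are blue, $w(u,v_i)<k$, and $\xi+v_1+\dots+v_j$ satisfies $H=H(u,t+1)$. By Lemma~\ref{lem:ex}(ii) with $r=1$, at least $j-1$ of these points satisfy $D_{v_i}V(\xi)<-t-1$, and so at least $(j-1)(j-2)$ of the $j(j-1)$ ordered pairs do. The Mecke formula gives
\[
\E\big[R(R-1)\cdots(R-j+1)\chi_H\big]\le k^j\frac j{j-2}\,\E\zeta(u)^2.
\]
Outside an event of probability at most $e^{-k/(8j^4)}=e^{-j/8}\le\kappa$ we have $R\ge k(1-\frac1{2j^2})$, and then $(R-j)^j\ge k^j(1-1/j)$. Consequently
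\begin{equation}\label{eq:Hz}
\P(H(u,t+1))\le(1+4/j)\,\E\zeta(u)^2+\kappa.
\end{equation}

\emph{Step 4: the gain from averaging.} For a blue location $y$ let
\[
f(y)=\int\phi\big(-t-\min\{h,\psi(y)\}\big)\dd\rho(h).
\]
Then $0\le f\le1$, $\zeta\le Pf$ and $|D_zf|\le\Delta_z$. By (HO), $\E f$ is constant, and $\E f\le g(t)$. The inequality $x\le1-\frac1m+\frac1mx^m$, valid for $x\ge0$, and the spectral theorem for $P^2$ give
\[
\|Pf\|_2^2\le\Big(1-\frac1m\Big)\|f\|_2^2+\frac1m\|P^mf\|_2^2.
\]
By \eqref{eq:var1} with $Q=P^m$ and \eqref{eq:param}, we have $\frac1n\E\|P^mf\|_2^2\le g(t)^2+\kappa/2$. Averaging \eqref{eq:Hz} over $u$, we obtain
\begin{equation}\label{eq:ag}
a(t+1)\le\Big(1+\frac4j\Big)g(t)\Big(1-\frac{1-g(t)}m\Big)+2\kappa.
\end{equation}

\emph{Step 5: iteration.} Let $y_i=g(i(b+1))$. By \eqref{eq:start}, $4/j\le(1-y_i)/(2m)$. Hence \eqref{eq:ga} and \eqref{eq:ag} give
\[
y_{i+1}\le y_i-\frac{y_i(1-y_i)}{2m}+3\kappa.
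\]
By \eqref{eq:start} and \eqref{eq:param}, $1-y_i\ge24m\kappa$. As long as $y_i\ge24m\kappa$ too, we have $y_i(1-y_i)\ge12m\kappa$, so that $y_{i+1}\le y_i-y_i(1-y_i)/(4m)$. This implies
\[
\frac{y_{i+1}}{1-y_{i+1}}\le\Big(1-\frac1{8m}\Big)\frac{y_i}{1-y_i}.
\]
The ratio is initially at most $4k_0\le1/\kappa$, so after $m^3$ such steps it would be at most $\kappa$. We conclude that $y_{m^3}\le24m\kappa$. Finally, \eqref{eq:qa}, \eqref{eq:param} and \eqref{eq:ag} yield
\[
q\le a\big(m^3(b+1)+1\big)\le2y_{m^3}+2\kappa\le50m\kappa.\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Comparison of the two problems}

\begin{proposition}[Interpolation]\label{prop:interp}
There is a universal constant $C$ such that
\[
|F_n^0(d^L)-F_n^1(d^L)|\le Cd^{L+1}(3/4)^{d/34}.
\]
\end{proposition}

\begin{proof}
Let
\[
\kappa=(3/4)^{d/34},\qquad K=\min\{\kappa^{-1},(2d^L)^{1/\alpha}\},\qquad\theta=\tfrac12K^\alpha\le d^L.
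\]
By (TS), for $n$ large and all $s$ we can take $\eta=2\kappa^{17}K^2$ in Proposition~\ref{prop:cavity}. Thus
\begin{equation}\label{eq:delta}
\Big(\frac1n\int\delta^2\dd\lambda_s\Big)^{1/2}\le12K^{3/2}\kappa^{5/2}\le12\kappa.
\end{equation}
Integrating \eqref{eq:cavity} over $t\in[-\theta,\theta]$, we see that $\E\psi(x)$ is within $\theta\kappa+2\theta\delta(x)$ of the number $\int_{-\theta}^\theta G\dd t-\theta$, which does not depend on $x$. By \eqref{eq:DV}, for a point $z$ located at $x$, the average of $\E D_zV$ over the price is within $2\theta\kappa$ of $\E\psi(x)$. The measures $\lambda_0$ and $\lambda_1$ have the same mass. Therefore \eqref{eq:poisson} and the symmetry between the colours give
\[
\frac1n\Big|\frac{\mathrm d}{\mathrm ds}\E_sV\Big|\le12\theta\kappa+\frac{4\theta}n\int\delta\dd(\lambda_0+\lambda_1)\le12\theta\kappa+48\theta\kappa\Big(\frac1{\sqrt{1-s}}+\frac1{\sqrt s}\Big),
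\]
where we used \eqref{eq:delta} and $\lambda_s=(1-s)\lambda_0+s\lambda_1$. Integrating in $s$ and recalling \eqref{eq:probes}, we get $|F_n^0(\theta)-F_n^1(\theta)|\le C\theta\kappa$. This is the claim if $\theta=d^L$.

Otherwise $K=1/\kappa$, and we bound $q$ for $s\in\{0,1\}$. The integrand in $\Gamma_{x,\theta}$ equals $1$ when $D_vV=\theta$ and $c(x,v)\le2\theta-\theta\kappa$. Since $1/\alpha\le d$,
\[
\E\Gamma_{x,\theta}\ge(1-\kappa)(1-\kappa/2)^{1/\alpha}Kq\ge Kq/2.
\]
Then \eqref{eq:cavity} gives $q\le e^{-Kq/2}+12\kappa$. It follows that either $q\le2K^{-1}\log K$ or $q\le13\kappa$, so in both cases $q\le d\kappa$. By \eqref{eq:raise}, $0\le F_n^s(d^L)-F_n^s(\theta)\le8d^{L+1}\kappa$, which completes the proof.
\end{proof}

\subsection{From partial to perfect matchings}

For $s\in\{0,1\}$, take $n$ red and $n$ blue independent locations with law $\lambda_s/n$. Let $\mathcal C_n^s$ be the least cost of a perfect matching, and let $\tilde V(\theta)\le\mathcal C_n^s$ be the value of $V$ when all prices equal $\theta$. Then
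\begin{equation}\label{eq:Cn}
\tfrac1n\mathcal C_n^0=(n\omega_d)^{p/d}W_p^p(\mu^n,\nu^n),\qquad\tfrac1n\mathcal C_n^1\to\beta(\alpha)\quad\text{in probability}.
\end{equation}
The sample can be turned into a Poisson process by adding or removing at most $2\sqrt n$ points on average. Hence, by \eqref{eq:DV},
\begin{equation}\label{eq:depoisson}
\big|\tfrac1n\E\tilde V(\theta)-F_n(\theta)\big|\le2\theta n^{-1/2}.
\end{equation}
The next lemma uses the standard argument by which expansion produces short augmenting paths, as in \cite[Chapter~10]{T95}.

\begin{lemma}[Completion]\label{lem:completion}
For $s\in\{0,1\}$ one has $\frac1n\E\mathcal C_n^s=F_n^s(n^{1/30})+o(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Here constants may depend on $d$, $p$ and the norm. Set $\varepsilon=n^{-2/d}$. We claim that, outside an event whose probability decays faster than any power of $n$, the graph of the red-blue pairs with $w\le Cn^{5/d}$ has the following property: every set $T$ of points of one colour has more than $n/2$ neighbours, or at least $(1+\varepsilon)|T|$ neighbours.

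If $s=1$, we may assume that the labels are distinct. The probability that some set of size $i\ge1$ has at most $\min\{2i,n/2\}$ neighbours is then at most $n^{3i+1}\exp(-in^{5/d}/2)$, and the claim follows. If $s=0$, divide the torus into $\ell^d$ equal cubes, with $\ell=\lfloor n^{(1-5/d)/d}\rfloor$. By Chernoff's bound we may assume that each cube contains between $(1-\varepsilon)n\ell^{-d}$ and $(1+\varepsilon)n\ell^{-d}$ points of each colour. Points of different colours in equal or adjacent cubes are neighbours. If $T$ meets more than two thirds of the cubes, it has more than $n/2$ neighbours. Otherwise, by the isoperimetric inequality on the discrete torus, adding the adjacent cubes multiplies the number of cubes by at least $1+1/(C\ell)$. The claim follows because $\varepsilon\ell\to0$.

Assume this property, and consider a matching which leaves a red point $u$ and a blue point $v$ unmatched. Orient the edges of the matching from blue to red, and the other edges of the graph from red to blue. Explore forwards from $u$ and backwards from $v$. Unless an augmenting path is found earlier, each exploration reaches more than $n/2$ blue points within $C\varepsilon^{-1}\log n$ steps, and so the two meet. In either case there is an augmenting path whose new edges cost at most $Cn^{(2+5\bar\alpha)/d}\log n<n^{1/30}$ in total. Hence $\tilde V(n^{1/30})=\mathcal C_n^s$. The exceptional event is negligible because $\mathcal C_n^s\le Cn^{1+\alpha}$, and we conclude by \eqref{eq:depoisson}.
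\end{proof}

\subsection{The torus}

For fixed $\theta$ we have $\frac1n\tilde V(\theta)\le\min\{2\theta,\frac1n\mathcal C_n^s\}$. By \eqref{eq:Cn} and \eqref{eq:depoisson},
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}F_n^1(\theta)\le\beta(\alpha).
\end{equation}
Since $w^\alpha\le1+w^{\bar\alpha}$, we have $\beta(\alpha)\le C_0-2$. By Proposition~\ref{prop:interp}, $F_n^s(d^L)\le C_0-1$ for $s=0,1$ and $n$ large.

Let $m_n=\lfloor n^{1/(2d)}\rfloor$ and $\varepsilon_m=\sum_{i\ge m}i^{-d/10}$, so that $\varepsilon_d\le e^{-d}$. By induction on $m\in\{d,\dots,m_n\}$, Proposition~\ref{prop:tail} gives
\[
F_n^s(m^L)\le C_0,\qquad F_n^s((m+1)^L)\le F_n^s(m^L)+m^{-d/10}.
\]
A last application, with $m=m_n$, gives $F_n^s(n^{1/30})\le F_n^s(m_n^L)+O(n^{1/30-1/18})$. By Lemma~\ref{lem:completion}, for every fixed $m\ge d$,
\begin{equation}\label{eq:sandwich}
F_n^s(m^L)-o(1)\le\tfrac1n\E\mathcal C_n^s\le F_n^s(m^L)+\varepsilon_m+o(1).
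\end{equation}

We now show that $F_n^0(\theta)$ has a limit $F(\theta)$ for every fixed $\theta$. Dilate the torus to volume $n$. Edges with $c\ge2\theta$ are never needed, so only points within a fixed distance interact. Pack the torus with cubes of side $R$, up to a fraction $o(1)$ of its volume, and keep only the points in the concentric cubes of side $R-C$, with $C$ depending on $\theta$, $p$ and the norm. Then $V$ becomes a sum over the cubes, of terms whose law does not depend on $n$. Each deleted point changes $V$ by at most $\theta$. Hence $F_n^0(\theta)$ is within $O(1/R)+o(1)$ of a number independent of $n$, and convergence follows by letting $R\to\infty$.

Since $\varepsilon_m\to0$, \eqref{eq:sandwich} shows that the limit \eqref{eq:c} exists, and that
\begin{equation}\label{eq:limit}
\omega_d^{p/d}c_{p,d}=\lim_{\theta\to\infty}F(\theta)\in\big[F(d^L),F(d^L)+e^{-d}\big].
\end{equation}
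For $s=1$, Fatou's lemma and \eqref{eq:sandwich} give $\beta(\alpha)\le\liminf_nF_n^1(d^L)+e^{-d}$. Together with \eqref{eq:upper} and Proposition~\ref{prop:interp}, this yields
\[
|\omega_d^{p/d}c_{p,d}-\beta(\alpha)|\le e^{-d}+Cd^{L+1}(3/4)^{d/34}.
\]
The right hand side is at most $e^{-d/120}$ for large $d$, because $\frac1{34}\log\frac43>\frac1{120}$.

\subsection{The cube}

Let $\alpha<1/2$. We take $S=[0,1]^d$, with $n$ times the Lebesgue measure and the cost $(n\omega_d\dist^d)^\alpha$, and define $\hat F_n$ and $\hat{\mathcal C}_n$ as before. Constants may depend on $d$, $p$ and the norm. The packing argument above shows that $\hat F_n(\theta)\to F(\theta)$. Let $\theta_n=Cn^\alpha$ exceed all costs. By \eqref{eq:depoisson}, $\frac1n\E\hat{\mathcal C}_n=\hat F_n(\theta_n)+o(1)$.

For $1\le\theta\le\theta_n$, divide $S$ into at most $Cn\theta^{-1/\alpha}$ cubes $Q$, within each of which $c<\theta$. Give the Poisson points independent prices, uniform in $[\theta/2,\theta]$. Almost surely all optimal matchings leave the same points unmatched, and those in the same cube have the same colour. Let $U_Q$ be the number of red minus the number of blue unmatched points in $Q$. By symmetry $\E U_Q=0$, and by Lemma~\ref{lem:ex}(i) $\sum_Q(D_zU_Q)^2\le1$. The Poincar\'e inequality gives $\sum_Q\E U_Q^2\le2n$, hence $\sum_Q\E|U_Q|\le Cn\theta^{-1/(2\alpha)}$. Using this matching as a competitor,
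\[
\hat F_n(2\theta)\le\hat F_n(\theta)+C\theta^{1-1/(2\alpha)}.
\]
The exponent is negative, so summing over dyadic values gives $0\le\hat F_n(\theta_n)-\hat F_n(\theta)\le C\theta^{1-1/(2\alpha)}$. Letting $n\to\infty$ and then $\theta\to\infty$, we find that $\frac1n\E\hat{\mathcal C}_n$ converges to the limit in \eqref{eq:limit}. This completes the proof of Theorem~\ref{thm:main}.

\section{The expansion for a fixed power}\label{sec:exp}

The coefficient in the next proposition was predicted in the physics literature, see \cite{HBM98}. We derive it from \eqref{eq:MP}.

\begin{proposition}\label{prop:exp}
As $\alpha\to0$ one has $\beta(\alpha)=1+(1-2\gamma)\alpha+o(\alpha)$.
\end{proposition}

\begin{proof}
Let $r=1/\alpha$ and $E_r(t)=((1+t/r)^+)^r$, so that $1+t\le E_r(t)\le e^t$. The solution $f$ in \eqref{eq:MP} is not identically zero. Hence the integral is finite for one value of $t$, and then for all, and $f$ decreases continuously from $1$ to $0$. Let $Y$, $Y'$ be independent with $\P(Y>t)=\P(Y'>t)=f(\frac12+\frac tr)$. By Fubini's theorem, \eqref{eq:MP} becomes
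\[
\P(Y>t)=e^{-H(t)},\qquad H(t)=\E E_r(t+Y),\qquad(1+\alpha)\beta(\alpha)=\E W^{1+\alpha},
\]
where $W=E_r(Y+Y')$. In particular $H(Y)$ is a standard exponential variable, and $\E W=\E H(Y)=1$.

Let $t_0$ satisfy $H(t_0)=1$. We show that $t_0$ is bounded uniformly in $r$. Since $\P(Y>t_0)=1/e$, we have $H(t)\ge E_r(t+t_0)/e$. Taking $t=t_0$ gives $1+2t_0\le e$. Moreover, $R=E_r(Y+t_0)$ satisfies $\E R=1$ and $R\le eH(Y)$. By the Paley--Zygmund inequality,
\[
\P(Y>-t_0-1)\ge\P(R\ge1/2)\ge a:=\frac1{8e^2}.
\]
It follows that $\log(1/a)\ge H(-t_0-1)\ge aE_r(-2t_0-2)\ge a(-2t_0-1)$, which bounds $t_0$ from below.

Since $E_r(t+u)\le E_r(t^+)E_r(u^+)$ and $R\le eH(Y)$, all moments of $W$, and of $E_r(t+Y)$ for fixed $t$, are bounded uniformly in $r$. Any sequence $r\to\infty$ has a subsequence along which $Y$ converges in law to some $Y_\infty\in[-\infty,\infty)$. Then $H(t)\to\ell e^t$, where $\ell=\E e^{Y_\infty}$, and $\ell>0$ because $t_0$ is bounded. Thus $e^{Y_\infty}$ is exponential with mean $1/\ell$, which forces $\ell=1$. Consequently $W$ converges in law to the product of two independent standard exponential variables, and
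\[
\E[W\log W]\to2\int_0^\infty te^{-t}\log t\dd t=2(1-\gamma).
\]
We conclude because $(1+\alpha)\beta(\alpha)=1+\alpha\,\E[W\log W]+O(\alpha^2)$.
\end{proof}

Corollary~\ref{cor:main} now follows from Theorem~\ref{thm:main}, from $\beta(1)=\pi^2/6$ and from Proposition~\ref{prop:exp}. For the Euclidean norm one also uses Stirling's formula, in the form $2\pi e\,\omega_d^{-2/d}=d+\log(\pi d)+o(1)$.

\section{Open problems and extensions}\label{sec:open}

\paragraph{The size of the error.} The shortest cycles in a bipartite graph have length four. The expansion of \cite{MP88,LPS17} suggests that their density governs the difference between $\omega_d^{p/d}c_{p,d}$ and $\beta(p/d)$. Our argument gives only a small power of this density, and says nothing about the sign of the difference. Our value of $d_0$ is also far too large to be of use in low dimension.

\paragraph{Larger powers.} We assumed that $p/d$ is bounded. It would be interesting to know how fast $p$ may grow before the mean field approximation fails. For $p\ge d/2$ we worked only on the torus, because Proposition~\ref{prop:tail} uses homogeneity. See \cite{HW26} for the comparison of boundary conditions in the case of the Euclidean norm.

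\paragraph{Other optimization problems.} One expects similar results for non-bipartite matching and for the travelling salesman problem, whose mean field versions are treated in \cite{W12}. The interpolating models make sense in both cases. However, Lemma~\ref{lem:infl} and Proposition~\ref{prop:tail} rely on the exchange properties of bipartite matchings, and a substitute for them would be needed.

\end{document}
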